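# Products of highly chromatic graphs: exactly which targets are possible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the graphs $K$ for which there are graphs $G,H$ of arbitrarily large chromatic number with $G\times H\to K$. They are exactly the graphs that receive a homomorphism from a generalised Mycielskian of an odd cycle. For every other $K$, any product that maps to $K$ has a factor of chromatic number at most $2|V(K)|$. The construction is explicit. For $K=K_4$ it shows that the Poljak–Rödl function equals $\min\{n,4\}$. We also determine all possible chromatic numbers of the subproducts of finitely many graphs, and classify the multiplicative Kneser graphs, Schrijver graphs and circular cliques.

## 1. Introduction

Graphs are finite, simple and nonempty, except that Borsuk graphs are infinite and exponential graphs may have loops. We write $G\to K$ if there is a homomorphism from $G$ to $K$. In the product $G\times H$, two pairs are adjacent if they are adjacent in both coordinates. The exponential graph $K^G$ has the maps $V(G)\to V(K)$ as vertices, with $\alpha\sim\alpha'$ if $\alpha(x)\sim\alpha'(y)$ whenever $x\sim y$. Thus $G\times H\to K$ if and only if $H\to K^G$.

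A graph $K$ is *multiplicative* if $G\times H\to K$ implies $G\to K$ or $H\to K$. Hedetniemi conjectured that every complete graph $K_c$ is multiplicative.

### Previous results

El-Zahar and Sauer [3] proved the conjecture for $c=3$. Together with the easy cases $c\le2$, this gives
$$\min\{\chi(G\times H),4\}=\min\{\chi(G),\chi(H),4\}.\tag{1}$$
Shitov [9] disproved the conjecture for large $c$. Counterexamples followed for $c=125$ (Zhu [19]), $c=13$ (Tardif [13]), $c\ge5$ (Wrochna [17]) and $c=4$ (Tardif [15]).

Wrochna's theorem concerns wide colourings. Write $\chi(\Gamma_dF)\le m$ if $F$ has an $m$-colouring in which the two ends of every walk of length exactly $d$ get different colours. He proved that if $c\ge\max\{a+1,2b+1,5\}$ and $\chi(\Gamma_{13}F)\le ab$, then $\chi(K_c^F)>c$.

The extent of the failure is measured by the Poljak–Rödl function [7]
$$f(n)=\min\{\chi(G\times H):\chi(G),\chi(H)\ge n\}.$$
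Tardif [15] proved $f(n)\le\lceil n/2\rceil+3$. In August 2026, Raanes [8] announced that $f(n)\le4$ for all $n$. Zeiss [18, §3.1] reports a gap in that proof, together with an unpublished correction that keeps Raanes's strategy and gives $f(n)\le5$. To our knowledge, five is the best bound not affected by this gap. Nothing below depends on either argument.

### New results

We solve the problem for every target graph. We need three definitions.

For $0<\delta<2$, the *Borsuk graph* $B(t,\delta)$ has the unit sphere $S^t\subset\mathbb R^{t+1}$ as its vertex set, with $p\sim p'$ if $\|p+p'\|\le\delta$.

For $r\ge1$ and odd $q\ge3$, the *generalised Mycielskian* $M_r(C_q)$ has vertices $(i,j)\in\mathbb Z_q\times\{0,\dots,r-1\}$ and an apex $*$. Its edges are
$$(i,0)\sim(i\pm1,0),\qquad (i,j)\sim(i\pm1,j+1)\quad(j<r-1),\qquad (i,r-1)\sim *.$$
For example, $M_1(C_3)=K_4$, and $M_2(C_5)$ is the Grötzsch graph. Sending $(i,j)$ to $(i,\max\{j-1,0\})$ and fixing the apex gives $M_{r+1}(C_q)\to M_r(C_q)$.

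Two walks are *equivalent*, written $\simeq$, if they are related by a sequence of the following moves:

- inserting or deleting a *backtrack*, $x\leftrightarrow xyx$;
- a *flip*, which replaces a subwalk $xyz$ by another walk $xy'z$.

A closed walk is *contractible* if it is equivalent to a walk of length zero.

**Theorem 1.** *For a graph $K$, the following are equivalent.*

- **(a)** *For every $n$ there are graphs $G,H$ with $\chi(G),\chi(H)\ge n$ and $G\times H\to K$.*
- **(b)** *There are graphs $G_1,\dots,G_s$, each of chromatic number greater than $2|V(K)|$, with $G_1\times\dots\times G_s\to K$.*
- **(c)** *$K$ has a closed walk $w$ of odd length such that $ww$ is contractible.*
- **(d)** *$M_r(C_q)\to K$ for some $r\ge1$ and some odd $q\ge3$.*
- **(e)** *$B(2,\varepsilon)\to K$ for some $\varepsilon>0$.*

The equivalence of (c), (d) and (e) is essentially known [6, 10, 11]; these conditions say that the box complex of $K$ has coindex at least two. What is new is that they are equivalent to (a) and (b). We prove all the implications we need.

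The case $K=K_4$ gives a complete proof of the four-colour bound announced by Raanes. The theorem also has the following consequences.

**Corollary 2 (wide colourings).** *For all $m,n$ there is an odd $d$ such that $\chi(\Gamma_dF)\le m$ implies $\chi(K_4^F)\ge n$. The same holds with $K_4$ replaced by any fixed $K$ satisfying (d).*

Here a graph with a loop has infinite chromatic number. Compared with Wrochna's theorem, four colours suffice, $m$ is unrestricted, and the lower bound is arbitrary. The price is that $d$ depends on $m$ and $n$. Our graphs are far larger than his.

**Corollary 3 (infinite families).** *Let $K$ satisfy (d) and let $n\ge3$. There are graphs $F_1,F_2,\dots$ with $\chi(F_i)=n$ and $F_i\times F_j\to K$ for all $i\ne j$.*

Tardif [14] obtained such families for $K=K_c$ with $c\ge5$ and $n=c+1$.

**Corollary 4 (all chromatic numbers of products).** *Let $\kappa$ assign a positive integer to each nonempty subset of $[s]=\{1,\dots,s\}$. There are graphs $G_1,\dots,G_s$ with $\chi(\prod_{i\in I}G_i)=\kappa(I)$ for all nonempty $I$ if and only if*
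$$\kappa(J)\le\kappa(I)\ \text{ whenever } I\subseteq J,\qquad \kappa(I)\ge\min\Big\{4,\ \min_{i\in I}\kappa(\{i\})\Big\}\ \text{ for all } I.$$
*In particular, $(\chi(G),\chi(H),\chi(G\times H))$ can equal $(a,b,c)$ exactly when $\min\{a,b,4\}\le c\le\min\{a,b\}$, and $f(n)=\min\{n,4\}$.*

**Corollary 5 (multiplicativity).** *No graph satisfying (d) is multiplicative. For integers $a\ge2b\ge2$:*

- *the Kneser graph $KG(a,b)$ is multiplicative if and only if $a\le2b+1$, and the same holds for the Schrijver graph $SG(a,b)$;*
- *the circular clique $K_{a/b}$ is multiplicative if and only if $a/b<4$.*

The multiplicative cases here are due to Wrochna [16] and Tardif [12].

**Corollary 6.** *It is undecidable whether a given graph $K$ satisfies (a).*

### Sources of the ideas

Raanes also takes a Borsuk graph as one factor and aims at the target $B(2,\varepsilon)$, so his intended argument would give (e)⇒(a). His other factor comes from an action of a fixed cyclic group, and his map comes from an existence theorem in equivariant topology.

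We instead use an Erdős–Hajnal shift graph whose tuple length grows with the dimension of the sphere, and we write the map down. It uses a tapered sum, the standard device in ergodic theory for approximating a function by a coboundary. Our converse uses walks modulo 4-cycles, as in [6, 16].

## 2. The construction

The *shift graph* $\mathrm{Sh}(k,N)$ has the increasing $k$-tuples from $[N]$ as vertices. For every $a_1<\dots<a_{k+1}$, it has an edge between $(a_1,\dots,a_k)$ and $(a_2,\dots,a_{k+1})$. We recall two classical facts.

**Lemma 7.**

1. *For fixed $k$, $\chi(\mathrm{Sh}(k,N))\to\infty$ as $N\to\infty$.*
2. *Every $B(t,\delta)$ has a finite subgraph of chromatic number at least $t+2$.*

*Proof.* (1) Take a proper $c$-colouring of $\mathrm{Sh}(k+1,N)$. Assign to $(a_1,\dots,a_k)$ the set of colours of the tuples $(a_1,\dots,a_k,b)$. The colour of $(a_1,\dots,a_{k+1})$ lies in the set assigned to $(a_1,\dots,a_k)$, but not in the set assigned to $(a_2,\dots,a_{k+1})$. Hence $\chi(\mathrm{Sh}(k,N))\le2^c$. Since $\mathrm{Sh}(1,N)=K_N$, the claim follows by induction.

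(2) Choose a finite set $X\subset S^t$ such that the open balls of radius $\delta/2$ about its points cover $S^t$. Colour $X$ with $t+1$ colours, and for each colour take the union of the corresponding balls. By the Borsuk–Ulam theorem for open covers [5], one of these $t+1$ sets contains an antipodal pair. So there are $p,p'\in X$ of the same colour with $\|p+p'\|<\delta$. ∎

**Theorem 8.** *Let $r\ge2$ be even, $q\ge3$ odd, and $t\ge1$. Put $L=\max\{3q,6r\}$ and $k=2tL^2+L$. For $N\ge k$, put*
$$\delta(N)=\frac1{4t(t+1)L^3(N+1)^{2t}}.\tag{2}$$
*Then $\mathrm{Sh}(k,N)\times B(t,\delta(N))\to M_r(C_q)$.*

The essential point is that $k$ does not depend on $N$. For example, $r=2$ and $q=3$ give a 4-colouring of $\mathrm{Sh}(288t+12,N)\times B(t,\delta(N))$ for every $N\ge k$.

The proof assigns a latitude and a longitude to each vertex of the product.

**Definition.** *$\varepsilon$-coordinates* on a graph $X$ are functions $u:V(X)\to[-1,1]$ and $\theta:V(X)\to\mathbb R$ such that, for every edge $zz'$:

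- **(C1)** $|u(z)+u(z')|\le\varepsilon$;
- **(C2)** if $|u(z)|<1$ or $|u(z')|<1$, then $\theta(z)-\theta(z')$ is within $\varepsilon$ of an odd integer.

We write $[x]_a^b=\min\{b,\max\{a,x\}\}$ for the truncation of $x$ to $[a,b]$.

**Proposition 9.** *Let $t,L$ be positive integers, let $k=2tL^2+L$ and $N\ge k$, and let $\delta$ be given by (2). Then $\mathrm{Sh}(k,N)\times B(t,\delta)$ has $(3/L)$-coordinates.*

*Proof.* Put $D=2tL^2$, so that $k=D+L$. Put $\Lambda=2(t+1)(N+1)^t$. For $p=(p_0,\dots,p_t)\in S^t$ and $b\in[N]$, define
$$y_b(p)=\Lambda\sum_{j=0}^tp_jb^j .$$

**Step 1: for each $p$, at most $t$ values of $b$ satisfy $|y_b(p)|<2$.**

Suppose that $b_0,\dots,b_t$ are distinct such values. The coefficient vector of each Lagrange polynomial $\prod_{j\ne i}(x-b_j)/(b_i-b_j)$ has $\ell_1$-norm at most $(N+1)^t$. Interpolation therefore gives
$$1\le\|p\|_1<(t+1)\cdot\frac2\Lambda\cdot(N+1)^t=1,$$
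a contradiction.

**Step 2: a function that detects sign changes.**

For nonempty $W\subseteq[N]$, let
$$\mu(W,p)=\max\Big\{\min_{b\in W}y_b(p),\ \min_{b\in W}\big(-y_b(p)\big)\Big\},\qquad g(W,p)=[\,2-\mu(W,p)\,]_0^1 .$$
The following properties are immediate.

- **(G1)** $g(W,p)=1$, unless the numbers $y_b(p)$, $b\in W$, are all $\ge1$ or all $\le-1$.
- **(G2)** $g(W,p)=0$ if these numbers are all $\ge2$ or all $\le-2$.
- **(G3)** As a function of the vector $(y_b(p))_{b\in W}$, $g$ is even and is 1-Lipschitz in the maximum norm.

Given $a_1<\dots<a_{k+1}$ in $[N]$, define the windows
$$W_j=\{a_j,\dots,a_{j+L}\}\qquad(1\le j\le D+1).$$
We claim that, for every $p$,
$$\sum_{j=1}^{D+1}g(W_j,p)\le3tL.\tag{3}$$

By (G2), a window with $g(W_j,p)>0$ contains either an element $b$ with $|y_b(p)|<2$, or a consecutive pair $a_i,a_{i+1}$ at which $y$ has opposite signs. There are at most $t$ such elements by Step 1, and each lies in at most $L+1$ windows. There are at most $t$ such pairs, because a nonzero polynomial of degree at most $t$ has at most $t$ roots. Each pair lies in at most $L$ windows. Since $0\le g\le1$, the sum is at most $t(2L+1)\le3tL$.

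**Step 3: the coordinates.**

A vertex $a=(a_1,\dots,a_k)$ of the shift graph determines the windows $W_1,\dots,W_D$. Define
$$u(a,p)=\frac1L\sum_{i=1}^L[\,y_{a_i}(p)\,]_{-1}^1,\qquad
\theta(a,p)=\sum_{j=1}^D\frac{D+1-j}{D}\,g(W_j,p).$$

Conditions (C1) and (C2) are symmetric in the two ends of an edge. We may therefore write an edge as $z=(a,p)$, $z'=(a',p')$, where
$$a=(a_1,\dots,a_k),\qquad a'=(a_2,\dots,a_{k+1}),\qquad\|p+p'\|\le\delta .$$
For every $b\in[N]$,
$$|y_b(p)+y_b(p')|\le\Lambda\delta(N+1)^t=\frac1{DL}.\tag{4}$$

*Verification of (C1).* The averages $u(a,p)$ and $u(a',p)$ share all but one term, so they differ by at most $2/L$. Truncation to $[-1,1]$ is odd and 1-Lipschitz, so (4) gives $|u(a',p)+u(a',p')|\le1/(DL)$. Hence $|u(z)+u(z')|\le3/L$.

*Verification of (C2).* The windows of $a'$ are $W_2,\dots,W_{D+1}$. So for every $x\in S^t$,
$$\theta(a,x)-\theta(a',x)=g(W_1,x)-\frac1D\sum_{j=2}^{D+1}g(W_j,x).\tag{5}$$

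Suppose that $|u(z)|<1$ or $|u(z')|<1$. Both averages involve only elements of $W_1$. By (G1), there is $x\in\{p,p'\}$ with $g(W_1,x)=1$. For this $x$, (3) and (5) give
$$|\theta(a,x)-\theta(a',x)-1|\le\frac{3tL}D=\frac3{2L}.$$
By (G3) and (4), we have $|g(W,p)-g(W,p')|\le1/(DL)$ for every $W$. Thus changing the second argument of $\theta$ from one of $p,p'$ to the other changes its value by at most $1/L$. Making this change in one of the two terms gives
$$|\theta(z)-\theta(z')-1|\le\frac3{2L}+\frac1L<\frac3L.$$
This proves (C2). ∎

**Lemma 10.**

1. *Let $r\ge2$ be even, $q\ge3$ odd, and $\varepsilon\le\min\{1/q,1/(2r)\}$. Every graph with $\varepsilon$-coordinates maps to $M_r(C_q)$.*
2. *If $0<\varepsilon\le1/3$, every graph with $\varepsilon$-coordinates maps to $B(2,5\varepsilon)$.*
3. *For each $\varepsilon>0$, the graph $B(2,\delta)$ has $\varepsilon$-coordinates when $\delta$ is small enough.*

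*Parts 1 and 2 also apply to infinite graphs.*

*Proof.* (1) For each vertex put $h=(r-\frac12)u$, and define its *level* $\lambda$ as follows.

- If $h\ge-\frac12$, let $\lambda$ be the even integer with $\lambda-1\le h<\lambda+1$.
- If $h<-\frac12$, let $\lambda$ be the odd integer with $\lambda-1\le-h<\lambda+1$.

Then $0\le\lambda\le r$, and $u=1$ implies $\lambda=r$. Also put $\iota=2\lfloor q\theta/2\rfloor\bmod q$. Map the vertex to $*$ if $\lambda=r$, and to $(\iota,\lambda)$ otherwise.

Consider an edge, and use primes for the values at its second end. By (C1), $|h+h'|<\frac12$. In particular, $h$ and $h'$ are not both less than $-\frac12$. If both are at least $-\frac12$, then both are less than $1$, so $\lambda=\lambda'=0$. In the remaining case, $\lambda-\lambda'$ is odd and $|\lambda-\lambda'|\le2+|h+h'|<3$. Thus in all cases
$$\lambda=\lambda'=0\quad\text{or}\quad|\lambda-\lambda'|=1.$$

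If one end has level $r$, the other has level $r-1$, and their images are adjacent.

Otherwise neither $u$ nor $u'$ equals $1$. By (C1) they are not both $-1$, so (C2) applies. Hence, modulo $q$, the number $q(\theta-\theta')/2$ lies in $[(q-1)/2,(q+1)/2]$. It follows that
$$\lfloor q\theta/2\rfloor-\lfloor q\theta'/2\rfloor\equiv(q\pm1)/2\pmod q.$$
So $\iota-\iota'=\pm1$ in $\mathbb Z_q$, and the images are again adjacent.

(2) Map a vertex to
$$\Psi(u,\theta)=\big(\cos(\pi u/2)\,e^{i\pi\theta},\ \sin(\pi u/2)\big)\in S^2\subset\mathbb C\times\mathbb R.$$
If both ends of an edge have $|u|=1$, then by (C1) their images are opposite poles. Otherwise choose an odd integer $j$ with $|\theta-\theta'-j|\le\varepsilon$. We have $-\Psi(u',\theta')=\Psi(-u',\theta'+j)$. The distance from this point to $\Psi(u,\theta)$ is at most $\pi\varepsilon/2+\pi\varepsilon<5\varepsilon$.

(3) For $x\in S^2$, put $u(x)=[2x_3]_{-1}^1$ and $\theta(x)=\arg(x_1+ix_2)/\pi$, with $\theta$ arbitrary at the poles. On an edge $xx'$ we have $|u(x)+u(x')|\le2\delta$. If $\delta\le1/4$ and one end has $|u|<1$, then $x$ and $-x'$ both lie in the compact band $|x_3|\le3/4$. On this band, $\theta$ is uniformly continuous as a map to $\mathbb R/2\mathbb Z$, and $\theta(-x')\equiv\theta(x')+1$. So (C2) holds for small $\delta$. ∎

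Theorem 8 follows from Proposition 9 and Lemma 10(1), since $3/L=\min\{1/q,1/(2r)\}$.

## 3. Proof of Theorem 1

The implication (a)⇒(b) is trivial. We prove (d)⇒(e)⇒(a) and (b)⇒(c)⇒(d).

**(d)⇒(e).** Since $M_{r+1}(C_q)\to M_r(C_q)$, we may take $r$ even. Parts 3 and 1 of Lemma 10 then give $B(2,\delta)\to M_r(C_q)\to K$ for small $\delta$.

**(e)⇒(a).** Suppose that $B(2,\varepsilon)\to K$, and let $n\ge3$. Choose an integer $L\ge9$ with $15/L\le\varepsilon$. Put $t=n-2$ and $k=2tL^2+L$.

By Lemma 7, choose $N$ so that $G=\mathrm{Sh}(k,N)$ has $\chi(G)\ge n$. Then choose a finite subgraph $H\subseteq B(t,\delta(N))$ with $\chi(H)\ge n$. Proposition 9 and Lemma 10(2) give $G\times H\to B(2,\varepsilon)\to K$.

The two remaining implications concern walks. Equivalence of walks preserves endpoints and parity of length. It is compatible with concatenation and is preserved by homomorphisms.

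**Lemma 11.** *Let $vv'$ be an edge and let $\beta=vv'v$. Suppose that two closed walks at $v$, of even length, are related by a sequence of moves in which every walk has length at most $2q$. Pad each of the two walks to length exactly $2q$ by appending copies of $\beta$. Then the padded walks are related by flips alone.*

*Proof.* It suffices to treat a single move, and the case of a flip is clear. Suppose that $y$ is obtained from $x$ by inserting a backtrack. The flip $abac\mapsto acac$ turns a backtrack at $a$ followed by the step $ac$ into the step $ac$ followed by a backtrack at $c$. Repeating this moves the inserted backtrack to the end of the walk, where one more flip turns it into $\beta$. So $y$ and $x\beta$ are related by flips, and the claim follows. ∎

**(b)⇒(c).** Let $\varphi:G_1\times\dots\times G_s\to K$ be a homomorphism. Passing to components, we may assume that each $G_i$ is connected. Choose an edge $v_iv_i'$ in each $G_i$, and put $v=(v_1,\dots,v_s)$ and $v'=(v_1',\dots,v_s')$.

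*Claim.* Two closed walks at $v$ of even length are equivalent in the product if their projections to every factor are equivalent.

To see this, pad both walks with $vv'v$ to the same, sufficiently large, length. By Lemma 11, their projections to each factor are then related by flips. A flip in one coordinate, with all other coordinates unchanged, is a flip in the product. Treating the coordinates one at a time proves the claim.

Now fix $i$, and partition the vertices $x$ of $G_i$ according to the value
$$\varphi(v_1,\dots,v_{i-1},x,v_{i+1},\dots,v_s).$$
There are at most $|V(K)|$ classes, and $\chi(G_i)>2|V(K)|$. So some class contains an odd cycle $O_i$. Choose a walk $P_i$ from $v_i$ to $O_i$ of even length; if necessary, add one step along $O_i$. Regard $O_i$ as a closed walk based at the end of $P_i$.

Let $z_i$ be the closed walk at $v$ whose $i$-th coordinate is $P_iO_iO_iP_i^{-1}$, and whose $j$-th coordinate alternates between $v_j$ and $v_j'$ for each $j\ne i$. Its image has the form
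$$\varphi(z_i)=Q_iR_iQ_i^{-1},$$
where $R_i$ corresponds to $O_iO_i$. By the choice of $O_i$, all vertices in even positions of $R_i$ are equal. Thus $R_i$ is a concatenation of backtracks, and $\varphi(z_i)$ is contractible.

Next, pad the odd closed walks $P_iO_iP_i^{-1}$ with backtracks to a common odd length. Let $z$ be the closed walk at $v$ that has these walks as its coordinates. The $i$-th projections of $zz$ and of $z_1\cdots z_s$ are both equivalent to $P_iO_iO_iP_i^{-1}$. By the claim, $zz\simeq z_1\cdots z_s$.

Therefore $w=\varphi(z)$ has odd length, and $ww\simeq\varphi(z_1)\cdots\varphi(z_s)$ is contractible.

**(c)⇒(d).** Let $w$ be based at $v$, and let $\beta=vv'v$ be a backtrack. Fix a sequence of moves that contracts $ww$. Choose an odd $q\ge3$ such that every walk in this sequence has length at most $2q$. Pad $w$ with copies of $\beta$ to a walk $w_1$ of length $q$.

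Deleting backtracks turns $w_1w_1$ into $ww$. So, by Lemma 11, $w_1w_1$ is related to $\beta^q$ by flips alone.

View a closed walk of length $2q$ as a map $x:\mathbb Z_{2q}\to V(K)$. For $i\in\mathbb Z_q$, let $x^0(i)$ and $x^1(i)$ be the values of $x$ at the even and the odd element of $\mathbb Z_{2q}$ congruent to $i$ modulo $q$. Then $x^0(i)\sim x^1(i\pm1)$, so $x^0$ and $x^1$ are adjacent in $K^{C_q}$. A flip changes at most one of $x^0,x^1$. Hence all the maps arising in a sequence of flips lie in one component of $K^{C_q}$.

For $x=w_1w_1$ we have $x^0=x^1$, so this vertex of $K^{C_q}$ has a loop. For $x=\beta^q$, the map $x^0$ is constant with value $v$. Thus there is a walk $\alpha_0,\dots,\alpha_r$ in $K^{C_q}$ from a looped vertex to this constant map. As $K$ is loopless, $r\ge1$. The assignment
$$(i,j)\mapsto\alpha_j(i),\qquad *\mapsto v$$
is a homomorphism $M_r(C_q)\to K$. This completes the proof of Theorem 1. ∎

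## 4. Proofs of the corollaries

In the first two proofs, fix an even $r$ and an odd $q$ with $M_r(C_q)\to K$. Once $t$ is chosen, $k$ and $\delta(N)$ are as in Theorem 8.

### Proof of Corollary 2

We may assume $m\ge2$. Put $t=m-1$, and choose $N$ with $\chi(\mathrm{Sh}(k,N))\ge n$. Choose an integer $e\ge\sqrt m/\delta(N)$ and put $d=2e+1$.

Let $S_1,\dots,S_m$ be the classes of a colouring witnessing $\chi(\Gamma_dF)\le m$. Let $\ell_i(v)$ be the distance from $v$ to $S_i$, possibly infinite. Define $x(v)\in\mathbb R^m$ by
$$x_i(v)=\begin{cases}(-1)^{\ell_i(v)}\big(1-\ell_i(v)/e\big)&\text{if }\ell_i(v)\le e,\\0&\text{otherwise.}\end{cases}$$

Let $vv'$ be an edge. If $\ell_i(v)=\ell_i(v')\le e$, there is an odd walk of length at most $d$ with both ends in $S_i$. Backtracks extend it to length exactly $d$, a contradiction. So the two distances either differ by one or both exceed $e$. In both cases $|x_i(v)+x_i(v')|\le1/e$. Hence $\|x(v)+x(v')\|\le\delta(N)$.

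Each $x(v)$ has a coordinate equal to $1$, so $\|x(v)\|\ge1$. On such vectors the map $x\mapsto x/\|x\|$ is odd and 1-Lipschitz, being the nearest-point projection onto the unit ball. Therefore $F\to B(t,\delta(N))$. Theorem 8 now gives $\mathrm{Sh}(k,N)\times F\to K$, that is, $\mathrm{Sh}(k,N)\to K^F$. ∎

### Proof of Corollary 3

We use a standard observation (compare Hajnal [4]):
$$\chi(A)\ge n\ \text{ and }\ \chi(S)>(n-1)^{|V(A)|}\quad\Longrightarrow\quad\chi(A\times S)\ge n.\tag{6}$$
Indeed, a proper $(n-1)$-colouring of $A\times S$ assigns a map $V(A)\to[n-1]$ to each vertex of $S$. Two adjacent vertices of $S$ must get the same map, and that map is then a proper colouring of $A$.

Put $t=n-2$ and $\delta_1=1$. Given $\delta_i$, choose a finite subgraph $A_i\subseteq B(t,\delta_i)$ with $\chi(A_i)\ge n$. Then choose $N_i$ with $\chi(\mathrm{Sh}(k,N_i))>(n-1)^{|V(A_i)|}$. Set
$$F_i=A_i\times\mathrm{Sh}(k,N_i),\qquad\delta_{i+1}=\min\{\delta_i,\delta(N_i)\}.$$
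By (6), $\chi(F_i)\ge n$. For $i<j$, the projections and Theorem 8 give
$$F_i\times F_j\to\mathrm{Sh}(k,N_i)\times B(t,\delta(N_i))\to K.$$
Finally, delete vertices from each $F_i$ until its chromatic number is exactly $n$. ∎

### Proof of Corollary 4

Necessity follows from the projections and from repeated use of (1).

For sufficiency, take subgraphs of the graphs in Corollary 3, with $K=K_4$ and $n$ large. This gives graphs $F_J$, indexed by the nonempty sets $J\subseteq[s]$, such that $\chi(F_J)=\kappa(J)$ and $\chi(F_J\times F_{J'})\le4$ for $J\ne J'$. Let $G_i$ be the disjoint union of the $F_J$ with $i\in J$.

The product $\prod_{i\in I}G_i$ is the disjoint union of the products $\prod_{i\in I}F_{J_i}$ over all choices of sets $J_i\ni i$. If all the $J_i$ equal one set $J$, then $J\supseteq I$. This term has chromatic number $\kappa(J)\le\kappa(I)$, with equality when $J=I$. Every other term has chromatic number at most
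$$\min\Big\{4,\min_{i\in I}\kappa(J_i)\Big\}\le\min\Big\{4,\min_{i\in I}\kappa(\{i\})\Big\}\le\kappa(I).$$
Hence $\chi(\prod_{i\in I}G_i)=\kappa(I)$. ∎

### Proof of Corollary 5

If $K$ satisfies (d), apply (a) with $n>\chi(K)$. Neither factor maps to $K$, so $K$ is not multiplicative.

Recall that $KG(a,b)$ is the disjointness graph of the $b$-subsets of $[a]$. Its induced subgraph $SG(a,b)$ consists of the *stable* sets, those with no two cyclically consecutive elements. If $a\le2b+1$, two distinct vertices have at most one common neighbour. So neither graph contains a 4-cycle, and graphs without 4-cycles are multiplicative [16].

Let $a\ge2b+2$. Gale's lemma in Schrijver's form [5, §3.5] gives points $v_1,\dots,v_{2b+2}\in S^2$ such that every open hemisphere contains the points indexed by some stable $b$-set. By compactness, there is $\varepsilon>0$ such that each $x\in S^2$ has a stable $b$-set $T(x)$ with $\langle x,v_i\rangle>\varepsilon$ for all $i\in T(x)$. If $\|x+y\|\le\varepsilon$, then $T(x)$ and $T(y)$ are disjoint. Thus
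$$B(2,\varepsilon)\to SG(2b+2,b)\subseteq SG(a,b)\subseteq KG(a,b),$$
and Theorem 1 applies.

The circular clique $K_{a/b}$ has vertex set $\mathbb Z_a$, with two vertices adjacent if their cyclic distance is at least $b$. It is multiplicative when $2\le a/b<4$ [12]. When $a\ge4b$, the vertices $0,b,2b,3b$ form a $K_4$, so (d) holds. ∎

### Proof of Corollary 6

Every finitely presented group can be realised by the closed walks of a graph modulo 4-cycles [1]. We need a version that controls parity, so we give the construction.

Fix a finitely presented torsion-free group $\Pi=\langle Y\mid\mathcal R\rangle$ with unsolvable word problem [2]. We may assume that its relators are nonempty and cyclically reduced. Given a reduced word $\gamma$ over $Y$, put
$$\Pi_\gamma=\langle Y,x\mid\mathcal R,\ x^2\gamma^{-1}\rangle.$$
If $\gamma=1$ in $\Pi$, then $x^2=1$ in $\Pi_\gamma$. Otherwise $\gamma$ has infinite order. In that case $\Pi_\gamma$ is an amalgamated free product of the torsion-free groups $\Pi$ and $\mathbb Z$, so it is torsion-free.

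To build a graph $K_\gamma$, start with a bouquet consisting of a 6-cycle for each element of $Y$ and a 5-cycle for $x$. Each relator traces a closed walk $(v_i)_{i\in\mathbb Z_{2l}}$ of even length $2l\ge6$, with $v_i\ne v_{i+2}$ for all $i$. For each relator, add:

- two new cycles $(v_i')$ and $(v_i'')$ of length $2l$;
- the edges $v_iv_i'$ and $v_i'v_i''$ for all $i$;
- a new vertex adjacent to every $v_i''$ with $i$ even.

The resulting graph $K_\gamma$ is the 1-skeleton of a subdivision into quadrilaterals of the presentation complex $X$ of $\Pi_\gamma$.

We check that every 4-cycle of $K_\gamma$ is null-homotopic in $X$. The bouquet has no 4-cycle, and each new vertex has at most one neighbour in the bouquet. This leaves three cases.

- The cycle avoids the bouquet. Then it lies inside one open disc of $X$.
- It contains exactly two bouquet vertices, consecutive on the cycle. Then it is a face $v_iv_i'v_{i+1}'v_{i+1}$.
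- It contains exactly one bouquet vertex. This would force $v_i=v_{i+2}$ for some $i$, which is impossible.

Conversely, the boundary of each quadrilateral face is contractible by a flip and two backtrack deletions. Hence a closed walk of $K_\gamma$ is contractible exactly when it is trivial in $\pi_1(X)=\Pi_\gamma$.

If $\gamma=1$ in $\Pi$, the 5-cycle witnesses (c). Suppose instead that $\gamma\ne1$. An odd closed walk is never contractible, so it represents a nontrivial element of the torsion-free group $\Pi_\gamma$. Its square is then nontrivial, and (c) fails.

By Theorem 1, $K_\gamma$ satisfies (a) if and only if $\gamma=1$ in $\Pi$. Since $K_\gamma$ is computable from $\gamma$, condition (a) is undecidable. ∎
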